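\documentclass[11pt]{amsart}
\usepackage{amssymb,tikz}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\fM}{\mathfrak M}
\newcommand{\gf}{\mathsf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Pointwise Ergodic Theorems for Expanding Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37A30, 42B25, 22D40, 43A90}
\keywords{Semi-radial averages, pointwise ergodic theorems, hyperbolic spaces, Besicovitch sets, local smoothing}

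\begin{document}

\begin{abstract}
We study almost everywhere convergence of the averages $A_tf(x)=\int_Kf(a_tkx)\,dk$ in probability-preserving actions of a simple Lie group $G$. For $\mathrm{SL}_2(\R)$, Nevo proved convergence when $f$ is $K$-finite and a further average is taken in $t$. We show that without these two hypotheses convergence fails, for an indicator function, in every nontrivial ergodic action of every noncompact $G$. For $G=\mathrm{SO}_0(n,1)$, $n\ge2$, we find exactly how much regularity along $K$ restores it. If $0<s<1$, then $A_tf$ converges almost everywhere, in all actions and for all $f$ with $s$ derivatives along $K$ in $L^p$, if and only if $p>n/(n-1)$ and $s>\max\{0,\,2/p-1,\,(n+1)/p-(n-1)\}$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Let $G$ be a connected noncompact simple Lie group with finite center and Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Let $K$ be the corresponding maximal compact subgroup, with Haar probability measure $dk$, and let $a_t=\exp(tH)$ with $0\ne H\in\mathfrak p$. Given a measure-preserving Borel action of $G$ on a standard probability space $(X,\mu)$, the \emph{semi-radial averages} are
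\begin{equation}\label{eq:A}
A_tf(x)=\int_Kf(a_tkx)\,dk .
\end{equation}
When $G=\mathrm{SO}_0(n,1)$ and $X=G/\Gamma$, this is the mean of $f$ over a sphere of radius $t$, lifted to the unit tangent bundle by its outward normal. Such averages underlie the quantitative Oppenheim theorem \cite{EMM} and the counting of saddle connections on flat surfaces \cite{EM}. As $t\to\infty$ they converge in norm to the conditional expectation $\E f$ on the invariant sets; see Veech \cite{Ve}. The known pointwise results are of four kinds.

\smallskip
(i) For $K$-invariant $f$ and $G=\mathrm{SO}_0(n,1)$, \eqref{eq:A} is a spherical mean. The maximal theorems of Stein \cite{St} and Bourgain \cite{Bo} were carried over to $\Hy^n$ by El Kohen \cite{Ko} and Ionescu \cite{Io}, and refined by Chen, Shen, Wang and Yan \cite{CSWY}. Nevo \cite{Ne1} and Nevo and Stein \cite{NS} proved the corresponding pointwise ergodic theorem for $n\ge3$ and $p>n/(n-1)$. See also the survey \cite{Ne2}.

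\smallskip
(ii) For $G=\mathrm{SL}_2(\R)$, Nevo \cite{Ne3} proved that
\[
\int_\R\eta(t-t')\,A_{t'}f\,dt'\longrightarrow\E f\quad\text{a.e.}
\]
if $\eta$ is a bump function of integral one and $f\in L^p$, $p>1$, is $K$-finite. This is the ergodic theorem used by Eskin and Masur \cite{EM}.

\smallskip
(iii) In rank one, Bowen and Nevo \cite{BN} treated every $f\in L\log L$, for averages over sectors of shells. These are regularized both in $t$ and along $K$.

\smallskip
(iv) For smooth $f$ on compact quotients, asymptotic expansions of $A_tf$ were obtained by Corso and Ravotti \cite{CR} and by Deng and Sun \cite{DS}.

\smallskip
These results leave open whether the averages \eqref{eq:A} themselves obey a pointwise ergodic theorem. To our knowledge this was undecided even for bounded functions on $\mathrm{SL}_2(\R)/\Gamma$.

\subsection{Main results}
Our first result says that they never do.

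\begin{thm}\label{thm:1}
Suppose that $G$ acts ergodically on $(X,\mu)$ and that $\mu$ is not a point mass. For every $0<\eps<1$ there are a Borel set $E$ with $\mu(E)<\eps$ and a sequence $t_i\to\infty$ such that
\[
\limsup_{i\to\infty}A_{t_i}\one_E(x)=1,\qquad \liminf_{i\to\infty}A_{t_i}\one_E(x)\le\mu(E)\qquad\text{for a.e. }x.
\]
\end{thm}

Since only countably many times occur, changing $\one_E$ on a null set does not help. Some regularity is therefore needed, and we determine how much when $G=\mathrm{SO}_0(n,1)$, $n\ge2$. Let $|\cdot|$ be the Hilbert--Schmidt norm on $K=\mathrm{SO}(n)$. For $0<s<1$ and $1\le p<\infty$, let $\cB^s_p$ be the space of functions on $X$ with
\[
\|f\|_{\cB^s_p}=\|f\|_p+\sup_{k\in K\setminus\{I\}}\frac{\|f\circ k-f\|_p}{|k-I|^s}<\infty .
\]
No regularity is required transversally to the $K$-orbits, and every $K$-finite $f\in L^p$ belongs to $\cB^s_p$. Put
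\begin{equation}\label{eq:sn}
s_n(p)=\max\Big\{0,\ \frac2p-1,\ \frac{n+1}p-(n-1)\Big\}.
\end{equation}

\begin{thm}\label{thm:2}
Let $\Gamma$ be a lattice in $G=\mathrm{SO}_0(n,1)$ and let $X=G/\Gamma$. If $p\le n/(n-1)$ or $s\le s_n(p)$, then there is a nonnegative $f\in\cB^s_p$ with
\[
\limsup_{t\to\infty,\ t\in\Q}A_tf(x)=\infty\qquad\text{for a.e. }x.
\]
\end{thm}

For the converse we let $t$ range over the reals, so a representative of $f$ must be chosen. Let $\Psi_m$ be the smooth average over the ball of radius $1/m$ in $K$, defined in \eqref{eq:Psi}. We call a Borel function $f$ \emph{normalized} if it agrees with $\lim_l\Psi_{2^l}f$ wherever this limit exists. Functions that are continuous along $K$-orbits are normalized. By Lebesgue's differentiation theorem on $K$, every $f\in L^1$ has a normalized representative.

\begin{thm}\label{thm:3}
Let $G=\mathrm{SO}_0(n,1)$, $n/(n-1)<p<\infty$ and $s_n(p)<s<1$. In every action, each normalized $f\in\cB^s_p$ satisfies
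\[
\Big\|\sup_{t\ge2}A_t|f|\Big\|_p\le C_{n,p,s}\|f\|_{\cB^s_p}
\qquad\text{and}\qquad
\lim_{t\to\infty}A_tf=\E f\quad\text{a.e.}
\]
\end{thm}

Theorems \ref{thm:2} and \ref{thm:3} give a necessary and sufficient condition, endpoints included; see Figure \ref{fig}. They apply to $\mathrm{SL}_2(\R)$ after factoring out the center. There any positive regularity suffices when $p\ge3$, more than $3/p-1$ derivatives are needed when $2<p<3$, and no regularity suffices when $p\le2$. We do not determine the threshold for other simple groups.

\begin{figure}[ht]
\begin{tikzpicture}[x=7cm,y=3.4cm]
\fill[gray!20] (0,0)--(.5,0)--(.75,.5)--(.8,.8)--(.8,1)--(0,1)--cycle;
\draw[->] (0,0)--(1,0) node[right]{$1/p$};
\draw[->] (0,0)--(0,1.1) node[left]{$s$};
\draw[very thick] (0,0)--(.5,0)--(.75,.5)--(.8,.8)--(.8,1);
\node[below] at (.5,0) {$\frac12$};
\node[right] at (.75,.47) {$\big(\frac{n-2}{n-1},\frac{n-3}{n-1}\big)$};
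\node[right] at (.8,.8) {$\big(\frac{n-1}{n},\frac{n-1}{n}\big)$};
\end{tikzpicture}
\caption{The case $n\ge4$. Convergence holds in the shaded region. It fails on the thick line and beyond it.}\label{fig}
\end{figure}

Section \ref{sec:2} contains the spectral estimates. In Section \ref{sec:3} we prove Theorem \ref{thm:1} with a Besicovitch set, and Theorem \ref{thm:2} with three explicit functions. Theorem \ref{thm:3} is proved in Section \ref{sec:4}. The case $n=2$ needs two further tools. One is local smoothing on $\Hy^2$, whose exponential loss in the radius we offset by $L^2$ decay, as in \cite{Io,CSWY}. The other is a Kakeya-type bound for light rays due to Green, Harris and Ou \cite{GHO}, which we rederive in the form we need from the work of Guth, Wang and Zhang \cite{GWZ}.

\section{Harmonic analysis on the Lorentz group}\label{sec:2}

Throughout the paper we use Varadarajan's compact model. Thus $X$ is a compact metric space, the action is continuous, and $\mu$ has full support. Implicit constants may depend on $n$, on the exponents, and on the parameters $\eps$ and $N$ below. They do not depend on the action or on $m$, $t$, $T$, $\lambda$.

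In this section $G=\mathrm{SO}_0(n,1)$, $\Hy^n=G/K$ has origin $o$, $d(o,a_to)=|t|$, and $\rho=(n-1)/2$. Let $M$ be the centralizer of $(a_t)$ in $K$. We identify $G/M$ with $T^1\Hy^n$ so that $g\mapsto ga_{-t}$ is the geodesic flow $\gf_t$. On the orbit functions $g\mapsto f(g^{-1}x)$, averaged over $M$, the operator $A_t$ becomes
\[
\cA_tF(z)=\int_{T^1_z\Hy^n}F(\gf_tv)\,dv,\qquad z\in\Hy^n,
\]
where $dv$ has mass one. We shall use Calder\'on's \emph{transference}. Suppose a maximal operator is formed with measures supported in $B_R=\{g:d(go,o)\le R\}$. A bound for it from $L^p(B_{R+1})$ to $L^p(B_1)$ gives the same bound on $L^p(X)$, multiplied by $Ce^{2\rho R/p}$. To see this, apply the bound to the orbit functions and integrate in $x$.

Fix $0\le\psi\in C_c^\infty(-1,1)$ with $\psi(0)>0$. For $m\ge2$ let
\begin{equation}\label{eq:Psi}
\Psi_mf(x)=c_m\int_K\psi(m^2|k-I|^2)\,f(kx)\,dk,
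\end{equation}
where $c_m\sim m^{\dim K}$ is chosen so that $\Psi_m1=1$. The same formula defines a self-adjoint contraction in any unitary representation. On $\Sp^{n-1}$, with its probability measure $db$, the operator $\Psi_m$ has a kernel $\mathsf k_m(b,b')$ supported in $|b-b'|\le1/m$, and
\begin{equation}\label{eq:ker}
|\nabla^j\mathsf k_m|\lesssim_j m^{2\rho+j},\qquad \|\Psi_m\|_{L^1\to L^2}\lesssim m^\rho .
\end{equation}

Let $\pi$ be an irreducible unitary representation with a $K$-fixed unit vector $v_0$, and set
\[
V_t=\Psi_m\pi(a_t)v_0 .
\]
In $\pi$ the operator $A_t\Psi_m$ is $f\mapsto\langle f,V_t\rangle v_0$. It vanishes in representations without a $K$-fixed vector. Let $P_t(b)=(\cosh t-b_1\sinh t)^{-1}$ be the Poisson kernel. By the classification of spherical representations and the formula for $\varphi_\nu(g^{-1}h)$ in \cite[Ch.~IV, Lemma 4.4]{He}, a nontrivial $\pi$ is of one of two types.
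\begin{itemize}
\item \emph{Principal series}, with parameter $\nu\in\R$. We may take $V_t=\Psi_mP_t^{\rho+i\nu}\in L^2(\Sp^{n-1})$.
\item \emph{Complementary series}, with parameter $0<\kappa<\rho$. Here
\begin{equation}\label{eq:pair}
\langle V_t,V_{t'}\rangle=\int_{\Sp^{n-1}}\Psi_mP_t^{\kappa}\cdot\Psi_mP_{t'}^{2\rho-\kappa}\,db .
\end{equation}
\end{itemize}
Write $b=(\tanh r,\omega\sech r)$ with $r\in\R$ and $\omega\in\Sp^{n-2}$, and put $y=\dist(r,[0,t])$. Then
\begin{equation}\label{eq:cyl}
db=c\sech^{2\rho}r\,dr\,d\omega,\qquad P_t=\frac{\cosh r}{\cosh(r-t)},\qquad P_t^\rho\,db\lesssim e^{-\rho t-2\rho y}\,dr\,d\omega .
\end{equation}
Consequently, for $t\ge0$,
\begin{equation}\label{eq:P}
\|P_t^\rho\|_2=1,\qquad\|P_t^\rho\|_1\lesssim e^{-\rho t/2},\qquad|\partial_t^NP_t^z|\lesssim(1+|z|)^NP_t^{\operatorname{Re}z}.
\end{equation}

\begin{lem}\label{lem:comp}
In the complementary series, for $t\ge1$ and uniformly in $\kappa$,
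\[
\|V_t\|\lesssim m^\rho e^{-\kappa t/4},\qquad\|\partial_t^NV_t\|\lesssim\min\{1,m^\rho t^{-N/2}\}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:P} and H\"older's inequality, $\|P_t^\kappa\|_1\lesssim e^{-\kappa t/2}$ and $\|\partial_t^NP_t^{2\rho-\kappa}\|_1\lesssim1$. Hence \eqref{eq:ker} and \eqref{eq:pair} give
\[
\|\partial_t^NV_t\|^2\lesssim m^{2\rho}\|\partial_t^NP_t^\kappa\|_1 .
\]
The case $N=0$ is the first claim. Since $\partial_t\log P_t=\tanh(r-t)$, we have $|\partial_t^NP_t^\kappa|\lesssim(\kappa^N+\sech^2(r-t))P_t^\kappa$. Also $\|\sech^2(r-t)\|_{L^2(db)}\lesssim e^{-t/2}$ and $\|P_t^\kappa\|_2\le1$. Therefore
\[
\|\partial_t^NP_t^\kappa\|_1\lesssim\kappa^Ne^{-\kappa t/2}+e^{-t/2}\lesssim t^{-N}.
\]
Finally, $\|\partial_t^N\pi(a_t)v_0\|^2$ is independent of $t$. It is the absolute value of the $2N$th derivative of the spherical function at $0$, which is bounded uniformly in $\kappa$.
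\end{proof}

For $\Lambda\ge1$ we define $\Theta(\Lambda)=m^{1/2}$ if $n=2$, and
\[
\Theta(\Lambda)=\begin{cases}1,&\Lambda\le m,\\ (m/\Lambda)^{\rho-1},&m\le\Lambda\le m^2,\\ m^\rho\Lambda^{1/2-\rho},&\Lambda\ge m^2,\end{cases}\qquad\text{if }n\ge3 .
\]
The function $\Theta$ is nonincreasing, while $\Lambda^\rho\Theta(\Lambda)$ is nondecreasing and at least $1$.

\begin{lem}\label{lem:prin}
In the principal series, let $\Lambda=2+|\nu|$, $t\ge1$ and $\eps>0$. Then
\begin{enumerate}
\item[(i)] $\|\partial_t^NV_t\|\lesssim\Lambda^N\min\{1,m^\rho e^{-\rho t/2}\}$;
\item[(ii)] $\|V_t\|\lesssim m^{3\rho}\Lambda^{\eps-\rho}e^{-\rho t/2}$;
\item[(iii)] $\|\int h(t)V_t\,dt\|\lesssim\Lambda^{\eps-1/2}\Theta(\Lambda)\|h\|_2$ whenever $h$ is supported in a subinterval of $[1,\infty)$ of length $3$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{eq:ker} and \eqref{eq:P}. It is enough to prove (ii) and (iii) with $C\eps$ in place of $\eps$. Put $w_t=P_t^{\rho+i\nu}$ and
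\[
R=\Lambda^{-\eps}\min\{\Lambda/m,\Lambda^{1/2}\}.
\]
If $R\le10$, let $L=0$ and $W_t=w_t$. Otherwise let $L=\log R$ and
\[
W_t=\big(\chi(r-t-L)+\chi(-r-L)\big)w_t,
\]
where $\chi$ is smooth, vanishes on $(-\infty,0]$, and equals $1$ on $[1,\infty)$. We claim that
\begin{equation}\label{eq:nonstat}
\|\Psi_m(w_t-W_t)\|_\infty\lesssim\Lambda^{-n}e^{-\rho t/2}.
\end{equation}
We may assume $R>10$, so that $m\le\Lambda\sim|\nu|$. Write $\Psi_m(w_t-W_t)$ as an integral in $(r,\omega)$. Its phase is $\nu\log P_t$, and
\[
q:=\partial_r\log P_t=\frac{\sinh t}{\cosh r\,\cosh(r-t)},\qquad|\partial_r^jq|\lesssim_j q .
\]
A derivative in $r$ costs $O(1+m\sech r)$ when it falls on $\mathsf k_m$, and $O(1)$ on the other factors of the amplitude. On the support we have $y\le L+1$. Each integration by parts therefore gains
\[
\frac{1+m\sech r}{|\nu|q}\lesssim\frac{e^{2y}+me^y}{\Lambda}\lesssim\Lambda^{-\eps}.
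\]
Repeating this and using \eqref{eq:P}, we obtain \eqref{eq:nonstat}.

Suppose that $\Lambda\ge m^2$. By \eqref{eq:ker} and \eqref{eq:cyl},
\[
\|\Psi_mW_t\|_2\lesssim m^\rho R^{-2\rho}e^{-\rho t/2}=m^\rho\Lambda^{2\rho\eps-\rho}e^{-\rho t/2}.
\]
With \eqref{eq:nonstat} this gives (ii) and (iii).

Suppose that $\Lambda\le m^2$. Then (ii) follows from (i). For (iii) we discard the contraction $\Psi_m$. Multiplication by $\sech^{\rho+i\nu}r$ maps the zonal functions in $L^2(db)$ isometrically, up to a constant, onto $L^2(dr)$. It sends $w_t$ to $k(r-t)$, where $k=\sech^{\rho+i\nu}$. If $R\le10$, then $\int h(t)W_t\,dt$ becomes $h*k$. Otherwise it becomes
\[
h*\big(k\,\chi(\cdot-L)\big)+\chi(-r-L)\,h*\big(k\one_{(-\infty,-L]}\big).
\]
The phase $\nu\log\cosh r$ has second derivative of size $|\nu|e^{-2l}$ on $l\le|r|\le l+1$. By van der Corput's lemma, the Fourier transforms of these convolution kernels are therefore bounded by a constant times
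\[
\sum_{l\ge\lfloor L\rfloor}e^{-\rho l}\min\{1,e^l\Lambda^{-1/2}\}.
\]
For $n=2$ the sum is $\lesssim\Lambda^{-1/4}\le\Lambda^{-1/2}m^{1/2}$. For $n\ge3$ it is $\lesssim\Lambda^{-1/2}e^{(1-\rho)L}\log\Lambda$, and $e^L\gtrsim\max\{1,\Lambda^{1-\eps}/m\}$. Plancherel's theorem now gives (iii).
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:3}

Theorem \ref{thm:1} rests on two lemmas, in which $G$ and $X$ are as in that theorem.

\begin{lem}\label{lem:phi}
There is a real $K$-invariant $\phi\in C(X)$ such that $t\mapsto\phi\circ a_t$ is smooth with values in $C(X)$, and $\phi'=\frac d{dt}\phi\circ a_t|_{t=0}$ is nonzero almost everywhere.
\end{lem}

\begin{proof}
Suppose that $X$ were a single $K$-orbit. Then $X=G/G_x$, where the stabilizer $G_x$ has finite covolume and positive dimension. By Borel's density theorem its Lie algebra is an ideal, so $G_x=G$. This is excluded. Hence there is a nonconstant $K$-invariant continuous function.

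Analytic vectors are dense in $C(X)$ by Nelson's theorem \cite{Nel}. Averaging over $K$, we find a nonconstant real $K$-invariant analytic vector $\phi$. For each $x$, the function $g\mapsto\phi'(gx)$ is real-analytic. If it vanishes identically, then $\phi$ is constant on $Gx$, because $K$ and $(a_t)$ generate $G$. But almost every orbit is dense, by ergodicity. So for a.e.\ $x$ we have $\phi'(gx)\ne0$ for a.e.\ $g$, and Fubini's theorem finishes the proof.
\end{proof}

The next lemma places Kahane's Besicovitch set \cite{Ka} along the orbits of the flow. For related constructions see \cite{Sa,GHO}.

\begin{lem}\label{lem:sweep}
For every $\eps>0$ there is a $K$-invariant Borel function $\mathsf t:X\to[0,1]$, with finitely many values, such that $E=\{a_{\mathsf t(x)}x:x\in X\}$ has measure less than $\eps$.
\end{lem}

\begin{proof}
Let $C$ be the set of sums $\sum_{i\ge1}c_i4^{-i}$ with $c_i\in\{0,1\}$. Let $C_N$ be the subset with $c_i=0$ for $i>N$. By Besicovitch's projection theorem, $C+vC$ is a null set for a.e.\ $v\in\R$; see \cite[Theorem 10.1]{Ma}. Let $\ell_N(v)$ be the measure of its $2\cdot4^{-N}$-neighborhood. Since $C+vC$ is compact, $\ell_N(v)\to0$ for a.e.\ $v$. As $\phi'\ne0$ a.e., we can fix $N$ with
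\begin{equation}\label{eq:small}
\int_X\int_1^2\min\{1,\ell_N(2+v\phi'(x))\}\,dv\,d\mu(x)<\eps .
\end{equation}

The intervals $J(c,c')=c+2c'+[0,4^{-N})$, with $c,c'\in C_N$, partition $[0,1)$. Let $\tau$ be the $1$-periodic function equal to $c'$ on $J(c,c')$. For small $\delta>0$, $v\in[1,2]$ and $\beta\in[0,1]$, set
\[
\mathsf t(x)=\delta\,\tau\big(v\phi(x)/\delta+\beta\big).
\]
A point $x$ lies in $E$ exactly when $v\phi(a_{-\delta c'}x)/\delta+\beta\in J(c,c')+\mathbb Z$ for some $c,c'\in C_N$. Uniformly in $x$ we have $\phi(a_{-\delta c'}x)=\phi(x)-\delta c'\phi'(x)+O(\delta^2)$. So if $\delta$ is small enough, $x\in E$ implies
\[
\dist\big(v\phi(x)/\delta+\beta,\ C+(2+v\phi'(x))C+\mathbb Z\big)<2\cdot4^{-N}.
\]
For fixed $x$ and $v$, this holds on a set of $\beta$ of measure at most $\ell_N(2+v\phi'(x))$. By \eqref{eq:small}, the mean of $\mu(E)$ over $(v,\beta)$ is less than $\eps$.
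\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
For $j\ge1$ take $\mathsf t_j$ and $E_j$ from Lemma \ref{lem:sweep}, with $\mu(E_j)<2^{-j}\eps$. Put $E=\bigcup_ja_jE_j$. Since $\mathsf t_j$ is $K$-invariant, $a_{j+\mathsf t_j(x)}kx\in a_jE_j$ for every $k\in K$. Thus
\[
A_{j+\mathsf t_j(x)}\one_E(x)=1\qquad\text{for all $j$ and }x.
\]
Let $(t_i)$ list the values of the functions $j+\mathsf t_j$ in increasing order. This proves the first claim.

For the second, let $f=\one_E-\mu(E)$. Then $\|A_tf\|_2^2=\int_K\langle f\circ(a_tka_{-t}),f\rangle\,dk$. For a.e.\ $k$, namely outside a proper parabolic subgroup, $a_tka_{-t}\to\infty$. The Howe--Moore theorem gives $\|A_tf\|_2\to0$. So a subsequence of $A_{t_i}\one_E$ tends to $\mu(E)$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
For each integer $R\ge1$ we construct a compactly supported, lower semicontinuous $F\ge0$ on $T^1\Hy^n$ with two properties. It has finite $\cB^s_p$ norm as a function on $G$, with $K$ acting on the right. And for every $z\in B(o,R)$ there is $t\ge R$ with $\cA_tF(z)=\infty$.

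This suffices. Indeed, $f_R(g\Gamma)=\sum_{\gamma\in\Gamma}F((g\gamma)^{-1})$ lies in $\cB^s_p$, and so does $f=\sum_R\eps_Rf_R$ for small $\eps_R>0$. For every $x$, the function $t\mapsto A_tf(x)$ is lower semicontinuous and equals $\infty$ at arbitrarily large times. It is therefore unbounded on the rationals near those times. In the rest of the proof constants may depend on $R$.

\smallskip
\emph{Case 1: $p\le n/(n-1)$.} We use Stein's example. Fix $z_0$ with $d(o,z_0)=2R$, and let $r$ be the distance from the base point to $z_0$. Put $F=r^{1-n}/\log(1/r)$ for $r<1/2$, and $F=0$ elsewhere. This function is $K$-invariant and lies in $L^p$. Moreover $\cA_tF(z)=\infty$ for $t=d(z,z_0)$.

\smallskip
For the other cases, let $h$ be the logarithm of the height in the upper half-space model, with $h(o)=0$. Put $c(v)=dh(v)\in[-1,1]$. With $c=c(v)$,
\begin{equation}\label{eq:geo}
h(\gf_tv)=h(v)-\log(\cosh t-c\sinh t),\qquad c(\gf_tv)=\frac{c\cosh t-\sinh t}{\cosh t-c\sinh t}.
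\end{equation}
Take $0\le\zeta\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$, and $0\le\chi\in C_c(\Hy^n)$ equal to $1$ on $B(o,4R+1)$. We set $F=\sum_{l\ge1}F_l$, where $F_l$ will satisfy
\begin{equation}\label{eq:Fl}
\|F_l\|_p\lesssim2^{-ls},\qquad\|\nabla_vF_l\|_p\lesssim2^{l(1-s)}.
\end{equation}
Here $\nabla_v$ is the gradient along the fibers. These bounds put $F$ in $\cB^s_p$, because $\sum_l2^{-ls}\min\{1,2^l\delta\}\lesssim\delta^s$.

\smallskip
\emph{Case 2: $s\le2/p-1$.} Let
\[
F_l=2^l\chi\,\zeta\big(2^l(h-2R)\big)\,\zeta(2^lc).
\]
Its support has measure $\lesssim4^{-l}$, which gives \eqref{eq:Fl}. Given $z$, define $t\ge R$ by $\log\cosh t=2R-h(z)$. If $v\in T^1_z\Hy^n$ and $c(v)=\tanh t$, then $h(\gf_tv)=2R$ and $c(\gf_tv)=0$ by \eqref{eq:geo}. Hence $F_l(\gf_tv)\ge2^l$ when $|c(v)-\tanh t|\ll2^{-l}$. These $v$ have measure $\gtrsim2^{-l}$. So $\cA_tF_l(z)\gtrsim1$ for all $l$.

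\smallskip
\emph{Case 3: $s\le(n+1)/p-(n-1)$.} Let
\[
F_l=2^{l(n-1)}\chi\,\zeta\big(4^l(h-2R)\big)\,\zeta\big(4^l(1-c)\big).
\]
Its support has measure $\lesssim2^{-l(n+1)}$, and $|\nabla_vc|\lesssim2^{-l}$ there. This gives \eqref{eq:Fl}. Given $z$, let $t=2R-h(z)$. By \eqref{eq:geo}, $F_l(\gf_tv)\ge2^{l(n-1)}$ when $1-c(v)\ll4^{-l}$. This cap has measure $\gtrsim2^{-l(n-1)}$. Again $\cA_tF_l(z)\gtrsim1$ for all $l$.
\end{proof}

\section{Proof of Theorem \ref{thm:3}}\label{sec:4}

From now on $G=\mathrm{SO}_0(n,1)$. We deduce Theorem \ref{thm:3} from the following statement about a single angular scale.

\begin{thm}\label{thm:scale}
Let $n/(n-1)<p<\infty$, $\eps>0$ and $m\ge2$. For every Borel $f\in L^p(X)$,
\begin{equation}\label{eq:scale}
\Big\|\sup_{t\ge2}A_t\Psi_m|f|\Big\|_p\lesssim m^{s_n(p)+\eps}\|f\|_p,
\end{equation}
and $A_t\Psi_mf\to\E f$ almost everywhere.
\end{thm}

Let $N$ be a large integer. Take $\eta_0\in C_c^\infty(-\frac12,\frac12)$ with integral $1$ and with vanishing moments of orders $1,\dots,N$. For $j\ge1$ put
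\[
\lambda=2^j,\qquad\eta_j(t)=\lambda\zeta(\lambda t),\qquad\zeta(t)=\eta_0(t)-\tfrac12\eta_0(t/2).
\]
Then $\sum_{j\le J}\eta_j=2^J\eta_0(2^J\cdot)$, and $\zeta$ is the $N$th derivative of a function in $C_c^\infty(-1,1)$. Write $u(t,x)=A_t\Psi_mf(x)$. For integers $T\ge2$ and $j\ge0$ define
\[
\fM_{T,j}f(x)=\sup_{T\le t\le T+1}|\eta_j*u(t,x)|,
\]
where the convolution is in $t$. We write $\|\fM_{T,j}\|_p$ for the operator norm on $L^p(X)$. After linearizing the supremum, the Riesz--Thorin theorem applies to these operators.

Theorem \ref{thm:scale} will follow from Proposition \ref{prop:high}, which treats $j\ge1$, and Proposition \ref{prop:low}, which treats $j=0$.

\begin{prop}\label{prop:high}
Let $n/(n-1)<p<\infty$. There are $C_0,c,\delta>0$, depending only on $n$ and $p$, with the following property. For every $\eps>0$ and all sufficiently large $N$, and for $j\ge1$,
\begin{align}
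\|\fM_{T,j}\|_p&\lesssim m^{s_n(p)+\eps}\lambda^\eps,\label{eq:fine}\\
\|\fM_{T,j}\|_p&\lesssim m^{C_0}\lambda^{-\delta}T^{-cN}.\label{eq:crude}
\end{align}
\end{prop}

The first bound is sharp in $m$, and the second is summable in $T$ and $j$. We start with the exponents $1$, $2$ and $\infty$.

\begin{lem}\label{lem:L2}
Let $j\ge1$. Then $\|\fM_{T,j}\|_1\lesssim\lambda$ and $\|\fM_{T,j}\|_\infty\lesssim1$. If $N$ is large in terms of $\eps$, then
\begin{align}
\|\fM_{T,j}\|_2&\lesssim\lambda^\eps\,\Theta(\lambda),\label{eq:2fine}\\
\|\fM_{T,j}\|_2&\lesssim m^{3\rho}\lambda^{\eps+1/2-\rho}\big(e^{-\rho T/2}+\lambda^{-1}T^{-N/2}\big).\label{eq:2crude}
\end{align}
\end{lem}

\begin{proof}
The first two bounds follow from $\|\eta_j\|_\infty\lesssim\lambda$ and $\|\eta_j\|_1\lesssim1$. For the others we use
\[
\sup_{[T,T+1]}|g|^2\lesssim\lambda\int_T^{T+1}\big(|g|^2+\lambda^{-2}|g'|^2\big)\,dt .
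\]
The kernel $\lambda^{-1}\eta_j'$ has the same form as $\eta_j$, so it is enough to estimate the first term. Decompose $L^2(X)$ as a direct integral of irreducible representations. By duality in $t$, we must bound $\lambda^{1/2}\sup_\pi b_\pi$, where
\[
b_\pi=\sup_{\|h\|_2\le1}\Big\|\int_T^{T+1}h(t)\,(\eta_j*V)_t\,dt\Big\| .
\]
The trivial representation contributes $0$. Integrating by parts,
\begin{equation}\label{eq:bpi}
b_\pi\lesssim\lambda^{-N}\sup_{T-1\le t\le T+2}\|\partial_t^NV_t\| .
\end{equation}
In the complementary series, Lemma \ref{lem:comp} gives $b_\pi\lesssim\lambda^{-N}\min\{1,m^\rho T^{-N/2}\}$. In the principal series with $\Lambda\le\lambda^{1-\eps}$, Lemma \ref{lem:prin}(i) gives $b_\pi\lesssim\lambda^{-\eps N}\min\{1,m^\rho e^{-\rho T/2}\}$. Both bounds are acceptable, since $\Theta(\lambda)\ge\lambda^{-\rho}$.

If $\Lambda>\lambda^{1-\eps}$, we move the convolution onto $h$. Parts (iii) and (ii) of Lemma \ref{lem:prin}, with the monotonicity properties of $\Theta$, give
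\[
b_\pi\lesssim\lambda^{C\eps-1/2}\Theta(\lambda)\qquad\text{and}\qquad b_\pi\lesssim m^{3\rho}\lambda^{C\eps-\rho}e^{-\rho T/2}.
\]
It remains to rename $\eps$.
\end{proof}

When $n=2$, Lemma \ref{lem:L2} gives no decay in $\lambda$. We obtain it from local smoothing, through the following result. Let $\sigma_tg(z)$ be the mean of $g\in C_c^\infty(\Hy^2)$ over the circle of radius $t$ about $z$. Regard it as a function $U(y)$ of $y=\cosh t-1$, and let $I^\alpha$ be the Riemann--Liouville integral based at $0$, continued analytically in $\alpha$. Up to a constant, El Kohen's maximal function of order $\alpha$ is
\[
\mathfrak m^\alpha g(z)=\sup_{y>0}|y^{-\alpha}I^\alpha U(y)| .
\]
By \cite[Theorem 1.2]{CSWY}, $\mathfrak m^\alpha$ is bounded on $L^4(\Hy^2)$ for $\alpha>-1/16$.

\begin{lem}\label{lem:LS}
If $n=2$ and $j\ge1$, then $\|\fM_{T,j}\|_4\lesssim m^4e^{T/4}\lambda^{-1/20}$.
\end{lem}

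\begin{proof}
Let $\alpha=1/20$. We have $U=I^\alpha(I^{-\alpha}U)$ and $|I^{-\alpha}U(y)|\le y^{-\alpha}\mathfrak m^{-\alpha}g(z)$. Estimating the difference of the kernels of $I^\alpha$ at two comparable points, we get
\[
|\sigma_tg(z)-\sigma_{t'}g(z)|\lesssim|t-t'|^\alpha\,\mathfrak m^{-\alpha}g(z),\qquad t,t'\ge1,\ |t-t'|\le1 .
\]
Since $\int\eta_j=0$, it follows by density that for all $g\in L^4(\Hy^2)$,
\begin{equation}\label{eq:rad}
\Big\|\sup_{T\le t\le T+1}\Big|\int_{\Hy^2}\frac{\eta_j(t-d(\cdot,w))}{\sinh d(\cdot,w)}\,g(w)\,dw\Big|\Big\|_4\lesssim\lambda^{-\alpha}\|g\|_4 .
\end{equation}

Use a global orthonormal frame to write $T^1\Hy^2=\Hy^2\times\Sp^1$. Let $\omega(z,w)$ be the direction at $w$ of the geodesic coming from $z$. Up to a constant, $\eta_j*\cA\Psi_mF(t,z)$ equals
\[
\int_{\Sp^1}\int_{\Hy^2}\frac{\eta_j(t-d(z,w))}{\sinh d(z,w)}\,\mathsf k_m(\omega(z,w),\omega')\,F(w,\omega')\,dw\,d\omega' .
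\]
Only $d(z,w)\ge1$ matters, so we may insert a smooth cutoff to $d(z,w)\ge1/2$. There the covariant derivatives of $\omega(\cdot,w)$ are bounded uniformly in $w$. For $z\in B(o,1)$, a Fourier series in $z$ then writes the cut-off factor $\mathsf k_m$ as
\[
\sum_{l\in\mathbb Z^2}e_l(z)\,c_l(w,\omega'),\qquad|e_l|\le1,\qquad\sum_l\|c_l\|_\infty\lesssim m^4 .
\]
Apply \eqref{eq:rad} to each $g=c_l(\cdot,\omega')F(\cdot,\omega')$, and use Minkowski's inequality. Transference costs a factor $e^{T/4}$.
\end{proof}

For \eqref{eq:fine} with $n=2$ we need an estimate for the adjoint light ray transform
\[
\cR F(t,y)=\int_{\Sp^1}F(y-t\omega,\omega)\,d\omega,\qquad(t,y)\in\R\times\R^2 .
\]
The next lemma is a dual form of the $L^{3/2}$ projection inequality of \cite{GHO}. We give a short derivation from the wave envelope estimate, pruning wave packets as in \cite{GMW}.

We first state that estimate. Let $l\ge1$, and cut $\Sp^1$ into dyadic arcs $\vartheta$ of length $\sigma$. Consider the planks
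\[
\Pi_\vartheta=\big\{(\xi_0,\xi):|\xi|\sim l,\ \dist(\xi/|\xi|,\vartheta)\lesssim\sigma,\ \big|\xi_0+|\xi|\big|\lesssim l\sigma^2\big\}
\]
and their dual boxes $\Pi_\vartheta^*$, centered at $0$. For each dyadic arc $\tau$ of length at least $\sigma$, let $U_\tau$ be a centered box comparable to the convex hull of $\bigcup_{\vartheta\subset\tau}\Pi_\vartheta^*$. Tile $\R^3$ by translates $U\parallel U_\tau$. If $\widehat{u_\vartheta}$ is supported in $\Pi_\vartheta$, then by \cite[Theorem 1.3]{GWZ} and a dilation,
\begin{equation}\label{eq:GWZ}
\Big\|\sum_\vartheta u_\vartheta\Big\|_4^4\lesssim\sigma^{-\eps}\sum_\tau\sum_{U\parallel U_\tau}\frac1{|U|}\Big(\int_U\sum_{\vartheta\subset\tau}|u_\vartheta|^2\Big)^2 .
\end{equation}

\begin{lem}\label{lem:ray}
Let $\lambda\ge2$, and let $\varpi$ be a measure on a fixed ball in $\R^3$. Suppose that $\varpi(B(Z,r))\le r^2$ for all $Z$ and $r$, and that $\varpi\le\lambda\,dZ$. Then for $q>3$ and $\eps>0$,
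\[
\|\cR F\|_{L^q(\varpi)}\lesssim\lambda^\eps\|F\|_{L^q(\R^2\times\Sp^1)} .
\]
\end{lem}

\begin{proof}
Let $\cC$ be the least constant such that
\begin{equation}\label{eq:C}
\varpi\{\cR F>\alpha\}\le\cC\,\alpha^{-3}\int F\qquad\text{for all }0\le F\le1\text{ and }0<\alpha\le1 .
\end{equation}
By Marcinkiewicz interpolation with the trivial $L^\infty$ bound, it suffices to show $\cC\lesssim\lambda^\eps$. We have $\|\cR F\|_{L^1(\varpi)}\lesssim\lambda\int F$. So $\cC$ is finite, and we may assume that $\lambda$ is large and $\alpha\ge1/\lambda$.

\smallskip
\emph{Step 1: decomposition.} Using smooth Fourier multipliers in $y$, split $F$ into a part with $|\xi|\lesssim1$ and pieces $F_{l,\sigma}$. Here $l\ge1$ and $l^{-1/2}\lesssim\sigma\le1$ are dyadic. On the Fourier support of $F_{l,\sigma}$ we have $|\xi|\sim l$, and the angle between $\xi$ and the line $\R\omega$ is $\sim\sigma$, or $\lesssim\sigma$ for the smallest $\sigma$. We treat $\xi$ near $\omega$; the part near $-\omega$ is symmetric. The kernels of these multipliers are bounded in $L^1$. So $F^+=|F_{l,\sigma}|$ satisfies $F^+\lesssim1$ and $\int F^+\lesssim\int F$.

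Take a Schwartz function $\chi(t)$ with $|\chi|\ge1$ on the support of $\varpi$ and with $\widehat\chi$ compactly supported. Put
\[
u_\vartheta=\chi(t)\,\cR(\one_\vartheta F_{l,\sigma}),\qquad\text{so that}\qquad\widehat{u_\vartheta}(\xi_0,\xi)=\int_\vartheta\widehat\chi(\xi_0+\xi\cdot\omega)\,\widehat{F_{l,\sigma}}(\xi,\omega)\,d\omega .
\]
This is supported in $\Pi_\vartheta$. For fixed $(\xi_0,\xi)$, the contributing $\omega$ have measure $\lesssim(l\sigma)^{-1}$. The Cauchy--Schwarz inequality gives the first of the bounds
\begin{equation}\label{eq:two}
\sum_\vartheta\|u_\vartheta\|_2^2\lesssim(l\sigma)^{-1}\int F,\qquad|u_\vartheta|^2\lesssim\sigma\,\cR(\one_\vartheta F^+).
\end{equation}
The second holds because $|u_\vartheta|\lesssim\cR(\one_\vartheta F^+)\lesssim\sigma$.

By \eqref{eq:two} and $\varpi\le\lambda\,dZ$, the pieces with $l>\lambda^2$ have total $L^2(\varpi)$ norm $\lesssim(\int F)^{1/2}$. By Bernstein's inequality, so does the part with $|\xi|\lesssim1$. Together they contribute $O(\alpha^{-2}\int F)$ to \eqref{eq:C}. There remain $O(\log^2\lambda)$ pairs $(l,\sigma)$. Fix one of them and put $u=\sum_\vartheta u_\vartheta$.

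\smallskip
\emph{Step 2: heavy boxes.} Let $D=\lambda^\eps$, and let $Q\ge1$ be a parameter. Call $U\parallel U_\tau$ \emph{heavy} if the mean of $\cR(\one_\tau F^+)$ over $U$ exceeds $Q\alpha$. Let $\Omega$ be the union of the concentric dilates $3DU$ of all heavy boxes.

Fix a dyadic length $r$. For $\omega$ in an arc $\tau$ of length $r$, let $F_r(y,\omega)$ be the mean of $F^+(y+y'-t'\omega,\omega)$ over $(t',y')\in4DU_\tau$. Then $F_r\lesssim1$ and $\int F_r\lesssim\int F$. Moreover, $\cR(\one_\tau F_r)(Z)$ is the mean of $\cR(\one_\tau F^+)$ over $Z+4DU_\tau$. Hence $\cR F_r\gtrsim D^{-3}Q\alpha$ on $3DU$ whenever $U\parallel U_\tau$ is heavy. Applying \eqref{eq:C} to a constant multiple of each $F_r$, we get
\begin{equation}\label{eq:Omega}
\varpi(\Omega)\lesssim\cC\,D^9(\log\lambda)(Q\alpha)^{-3}\int F .
\end{equation}

\smallskip
\emph{Step 3: pruning.} Let $\Omega_\vartheta$ be the union of the boxes $2DU$, over all heavy $U\parallel U_\tau$ with $\tau\supset\vartheta$. Take a Schwartz function $\Phi_\vartheta$ of integral $1$, adapted to $\Pi_\vartheta^*$, whose Fourier transform is supported in a small multiple of the dual box. Put
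\[
\phi_\vartheta=(1-\one_{\Omega_\vartheta})*\Phi_\vartheta,\qquad\widetilde u=\sum_\vartheta\phi_\vartheta u_\vartheta .
\]
Then $|\phi_\vartheta|\lesssim1$. Since $\Pi_\vartheta^*\subset CU_\tau$, we have $\phi_\vartheta=O(\lambda^{-10})$ on every heavy $U\parallel U_\tau$ with $\tau\supset\vartheta$, and $\phi_\vartheta=1+O(\lambda^{-10})$ outside $\Omega$. In particular $|u-\widetilde u|\lesssim\lambda^{-10}$ outside $\Omega$.

By the second bound in \eqref{eq:two}, the mean of $\sum_{\vartheta\subset\tau}|\phi_\vartheta u_\vartheta|^2$ over any $U\parallel U_\tau$, heavy or not, is $\lesssim\sigma Q\alpha$. The functions $\phi_\vartheta u_\vartheta$ have Fourier support in planks of the same kind as $\Pi_\vartheta$. So \eqref{eq:GWZ} and the first bound in \eqref{eq:two} give
\[
\|\widetilde u\|_4^4\lesssim\lambda^{2\eps}\,l^{-1}Q\alpha\int F .
\]
The Fourier support of $\widetilde u$ lies in a ball of radius $O(l)$, and $\varpi(B(Z,r))\le r^2$. Therefore
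\begin{equation}\label{eq:L4}
\int|\widetilde u|^4\,d\varpi\lesssim l\,\|\widetilde u\|_4^4\lesssim\lambda^{2\eps}Q\alpha\int F .
\end{equation}

Use \eqref{eq:Omega} and \eqref{eq:L4} to bound $\varpi\{|u|\gtrsim\alpha/\log^2\lambda\}$, and sum over $(l,\sigma)$. We obtain
\[
\cC\le C_\eps\lambda^{10\eps}\big(Q+\cC Q^{-3}\big).
\]
Choosing $Q^3=2C_\eps\lambda^{10\eps}$ gives $\cC\lesssim\lambda^{14\eps}$.
\end{proof}

\begin{lem}\label{lem:Lq}
If $n=2$, $j\ge1$ and $q>3$, then $\|\fM_{T,j}\|_q\lesssim\lambda^\eps$.
\end{lem}

\begin{proof}
Put $g=(\Psi_m|f|)\circ a_T$, so that $\|g\|_q\le\|f\|_q$. Since $A_{T+t}\Psi_m|f|=A_tg$,
\[
\fM_{T,j}f\lesssim\sup_{0\le t\le1}\lambda\int_{|t'-t|<1/\lambda}A_{t'}g\,dt' .
\]
This removes both $T$ and $m$, and transference now costs only a constant. By H\"older's inequality it suffices to prove
\begin{equation}\label{eq:lin}
\int_{B(o,1)}\lambda\int_{|t-t(z)|<1/\lambda}(\cA_tF(z))^q\,dt\,dz\lesssim\lambda^{\eps}\|F\|_q^q
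\end{equation}
for every measurable $t(z)\in[0,1]$ and every $F\ge0$ supported in a fixed compact set.

Realize $\Hy^2$ as the unit hyperboloid in Minkowski space $\R^{1+2}$. To a unit vector $v$ at $z$ attach the null line $z+\R(z+v)$. This identifies $T^1\Hy^2$ diffeomorphically with the set of null lines that meet the open forward cone. We give the line $\{(t,y+t\omega):t\in\R\}$ the coordinates $(y,\omega)$, and write $\widetilde F$ for $F$ in these coordinates. Then $\|\widetilde F\|_q\sim\|F\|_q$.

The vector $\gf_tv$ is based at
\[
z\cosh t+v\sinh t=e^{-t}z+(z+v)\sinh t,
\]
and its null direction is that of $z+v$. So, as $v$ ranges over $T_z^1\Hy^2$, the lines attached to $\gf_tv$ are exactly the null lines through $e^{-t}z$. Hence $\cA_tF(z)\sim\cR\widetilde F(e^{-t}z)$ for $z\in B(o,1)$.

The map $(z,t)\mapsto e^{-t}z$ is a diffeomorphism onto the open forward cone. It sends the measure in \eqref{eq:lin} to a measure that satisfies the hypotheses of Lemma \ref{lem:ray}, up to a constant factor. This proves \eqref{eq:lin}.
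\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
First let $n\ge3$. If $p\ge2$, interpolate \eqref{eq:2fine} and \eqref{eq:2crude} with the $L^\infty$ bound. Since $\Theta\le1$ and $\rho\ge1$, this gives \eqref{eq:fine} and \eqref{eq:crude}.

If $p<2$, put $\theta=2/p-1$ and interpolate with the $L^1$ bound. The condition $p>n/(n-1)$ says exactly that
\[
\theta+(1-\theta)(1/2-\rho)<0 .
\]
So \eqref{eq:2crude} gives \eqref{eq:crude}. From \eqref{eq:2fine} we get $\|\fM_{T,j}\|_p\lesssim\lambda^\eps\cdot\lambda^\theta\Theta(\lambda)^{1-\theta}$. The function $\lambda^\theta\Theta(\lambda)^{1-\theta}$ increases on $[1,m]$, is a power on $[m,m^2]$, and decreases afterwards. Its values at $m$ and $m^2$ are
\[
m^{2/p-1}\qquad\text{and}\qquad m^{2\theta+(1-\rho)(1-\theta)}=m^{(n+1)/p-(n-1)} .
\]
This proves \eqref{eq:fine}.

Now let $n=2$, so that $p>2$. If $p>3$, then \eqref{eq:fine} is Lemma \ref{lem:Lq}. If $p\le3$, interpolate that lemma, for $q$ close to $3$, with $\|\fM_{T,j}\|_2\lesssim m^{1/2}\lambda^\eps$. The exponent of $m$ tends to $3/p-1$ as $q\downarrow3$.

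It remains to prove \eqref{eq:crude} for $n=2$. Interpolate Lemma \ref{lem:LS} with the $L^\infty$ bound or with \eqref{eq:2fine}. For some $\delta_1=\delta_1(p)>0$ we get
\begin{equation}\label{eq:a}
\|\fM_{T,j}\|_p\lesssim m^4e^T\lambda^{-2\delta_1}.
\end{equation}
Interpolating \eqref{eq:2crude} with the $L^\infty$ bound gives
\begin{equation}\label{eq:b}
\|\fM_{T,j}\|_p\lesssim m^2\lambda^\eps\big(e^{-T/(2p)}+\lambda^{-2/p}T^{-N/p}\big).
\end{equation}
If $\lambda^{\delta_1}\ge e^{2T}$, then \eqref{eq:a} is at most $m^4e^{-T}\lambda^{-\delta_1}$. Otherwise $e^{-T/(2p)}\le e^{-T/(4p)}\lambda^{-\delta_1/(8p)}$, and we use \eqref{eq:b} with $\eps$ small in terms of $p$. In both cases \eqref{eq:crude} follows.
\end{proof}

We turn to $j=0$. Let $\beta_Rf(x)$ be the mean of $f(gx)$ over $g\in B_R$. We use the maximal theorem for balls \cite{NS,BN}: for $p>1$, $\|\sup_{R\ge1}\beta_R|f|\|_p\lesssim\|f\|_p$.

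\begin{prop}\label{prop:low}
For $1<p<\infty$ we have $\|\sup_T\fM_{T,0}f\|_p\lesssim(\log m)\|f\|_p$. Moreover, $\eta_0*u(t,\cdot)\to\E f$ almost everywhere for $f\in L^2(X)$.
\end{prop}

\begin{proof}
We have $\fM_{T,0}f\lesssim S_Tf:=\int_{T-1}^{T+2}A_t\Psi_m|f|\,dt$ and $\|S_Tf\|_p\le3\|f\|_p$. Let $t_0=\log m$. The terms with $T\le t_0+1$ are simply added up.

For larger $T$, the operator $S_T$ is given by a right $K$-invariant measure on $G$. By \eqref{eq:ker}, its image in $\Hy^n$ has density $\lesssim m^{2\rho}e^{-2\rho T}=e^{-2\rho(T-t_0)}$. It is carried by points $w$ at distance $t\in[T-1,T+2]$ from $o$, whose direction makes an angle $\theta\lesssim1/m$ with that of $a_{t_0}o$. For such points,
\[
\cosh d(w,a_{t_0}o)=\cosh(t-t_0)+(1-\cos\theta)\sinh t\,\sinh t_0\lesssim e^{T-t_0}.
\]
So the support lies in $B(a_{t_0}o,T-t_0+C)$, a ball of volume $\sim e^{2\rho(T-t_0)}$. It follows that
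\[
S_Tf\lesssim\beta_{T-t_0+C}\big(|f|\circ a_{t_0}\big),
\]
and the maximal theorem for balls gives the first claim.

It now suffices to prove convergence on a dense subset of $L^2(X)$. It is clear for invariant functions. Suppose that the spectral decomposition of $f$ omits the trivial representation and the complementary series with $\kappa<\kappa_0$, for some $\kappa_0>0$. By Lemmas \ref{lem:comp} and \ref{lem:prin}(i), $\|u(t,\cdot)\|_2$ decays exponentially. Hence $\int_1^\infty|u(t,x)|\,dt<\infty$ for a.e.\ $x$, and $\eta_0*u(t,x)\to0$. Functions of these two kinds span a dense subspace.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Let $f$ be continuous. Then $u(\cdot,x)$ is continuous, so $u=\sum_{j\ge0}\eta_j*u$ at every point. Consequently
\[
\sup_{t\ge2}|u(t,\cdot)|\le\sup_T\fM_{T,0}f+\sum_{T\ge2}\sum_{j\ge1}\fM_{T,j}f .
\]
Proposition \ref{prop:low} controls the first term. Put $B=C_0/\delta$, and take $N$ so large that $\eps(cN-1)\ge C_0$. By \eqref{eq:crude}, the terms with $T>m^\eps$ or $\lambda>m^B$ have total norm $O(\|f\|_p)$. There are $O(m^\eps\log m)$ other terms. By \eqref{eq:fine}, each has norm $\lesssim m^{s_n(p)+(B+1)\eps}\|f\|_p$. After renaming $\eps$, this proves \eqref{eq:scale} for continuous $f$.

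The double sum is finite almost everywhere, so $\sum_{j\ge1}\fM_{T,j}f\to0$ a.e.\ as $T\to\infty$. With Proposition \ref{prop:low}, this gives $u(t,\cdot)\to\E f$ a.e.

The operators $A_t\Psi_m$ are positive. So \eqref{eq:scale} extends to lower semicontinuous $f\ge0$ by monotone convergence. It extends to all Borel $f\in L^p$, because $|f|$ has lower semicontinuous majorants with norm arbitrarily close to $\|f\|_p$. Convergence for such $f$ follows from \eqref{eq:scale} and the density of $C(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The $K$-orbits on which $f$ is not integrable form a $K$-invariant null set $X_0$. Apply \eqref{eq:scale} to $\one_{X_0}=\Psi_2\one_{X_0}$. For a.e.\ $x$ we get $A_t\one_{X_0}(x)=0$ for all $t\ge2$. So we may assume that $f=0$ on $X_0$. Put $f_l=\Psi_{2^l}f$ and
\[
g_l(x)=2^{l\dim K}\int_{|k-I|\le2^{1-l}}|f(kx)-f(x)|\,dk .
\]
Then $\|g_l\|_p\lesssim2^{-ls}\|f\|_{\cB^s_p}$. The difference $f_{l+1}(x)-f_l(x)$ is an average of $f(kx)-f(k'x)$ with $|k'k^{-1}-I|\le2^{1-l}$. Hence $|f_{l+1}-f_l|\lesssim\Psi_{2^{l+1}}g_l$ everywhere.

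Let $h_L=\sum_{l\ge L}|f_{l+1}-f_l|$, and fix $0<\eps<s-s_n(p)$. By Theorem \ref{thm:scale},
\begin{equation}\label{eq:tail}
\Big\|\sup_{t\ge2}A_th_L\Big\|_p\lesssim2^{-L(s-s_n(p)-\eps)}\|f\|_{\cB^s_p}.
\end{equation}
Wherever $h_L$ is finite, $\lim_lf_l$ exists and equals $f$, since $f$ is normalized. Thus $|f-f_L|\le h_L$ everywhere. Taking $L=1$ and using \eqref{eq:scale} with $m=2$, we obtain the maximal inequality. Finally, $A_tf_L\to\E f$ a.e.\ by Theorem \ref{thm:scale}, so
\[
\limsup_{t\to\infty}|A_tf-\E f|\le\sup_{t\ge2}A_th_L\qquad\text{a.e.}
\]
Letting $L\to\infty$ in \eqref{eq:tail} completes the proof.
\end{proof}

\end{document}
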